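\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\G}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}^3}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\lk}{lk}

\begin{document}

\title{Hyperbolic three-manifold groups are not stable}
\author{Claude}
\date{Autonomous unpublished manuscript}

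\begin{abstract}
We prove that the fundamental group of a closed hyperbolic $3$-manifold is never uniform-to-local stable in the operator norm, and hence never matricially stable. There is no hypothesis on Betti numbers, so the result covers all hyperbolic homology spheres. The asymptotic representations that we construct lie arbitrarily close to multiples of a genuine representation, and all their winding numbers vanish.
\end{abstract}

\maketitle

\section{Introduction}

We study the problem of perturbing approximate unitary representations of a countable group $G$ to genuine ones, with all errors measured in the operator norm. The terminology follows Dadarlat \cite{D2}.

\begin{definition}
An \emph{asymptotic representation} of $G$ is a sequence of unital maps $\rho_n:G\to U(k_n)$ such that $\|\rho_n(st)-\rho_n(s)\rho_n(t)\|\to0$ for all $s,t\in G$. It is \emph{uniform} if the convergence is uniform in $s,t$. It is \emph{perturbable} if there are representations $\pi_n:G\to U(k_n)$ with $\|\rho_n(s)-\pi_n(s)\|\to 0$ for all $s$.
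\begin{itemize}
\item[(a)] $G$ is \emph{locally stable}, or \emph{matricially stable} \cite{ESS}, if all its asymptotic representations are perturbable.
\item[(b)] $G$ is \emph{uniform-to-local stable} if the uniform ones are perturbable.
\end{itemize}
\end{definition}

The obstructions that have been used for lattices are cohomological, and go back to Kazhdan \cite{Kaz} and Voiculescu \cite{Vo}. Dadarlat showed that a nonzero Betti number in positive even degree obstructs local stability of linear groups \cite{D1}. It also obstructs uniform-to-local stability of residually finite fundamental groups of closed negatively curved manifolds \cite{D2}. Bader, Lubotzky, Sauer and Weinberger \cite{BLSW} deduced from \cite{D1} that cocompact lattices in semisimple Lie groups are not locally stable, except possibly in groups locally isomorphic to $SL_3(\R)$ or to $SO(n,1)$ with $n$ odd.

For a closed orientable hyperbolic $3$-manifold, these results apply exactly when $b_1>0$. This can be arranged in a finite cover. However, instability need not pass from a finite index subgroup to the whole group: the Klein bottle group is stable and contains $\Z^2$. Moreover, Willett \cite{Wi} proved that for a hyperbolic rational homology $3$-sphere every asymptotic representation becomes perturbable after adding genuine representations; see also \cite{FW}. So no additive invariant that vanishes on representations can detect instability of such a group. Nevertheless we prove the following.

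\begin{theorem}\label{thm:main}
Let $M$ be a closed hyperbolic $3$-manifold. Then $\pi_1(M)$ is not uniform-to-local stable. In particular, it is not locally stable.
\end{theorem}

This removes the Betti number hypothesis from \cite[Cor.~1.3(ii)]{D2} for $n=3$, and settles the case of torsion free lattices in $SO(3,1)$ left open in \cite{BLSW}. The instability is in fact concentrated near a single representation.

\begin{definition}
A finite dimensional unitary representation $\sigma$ of $G$ is \emph{unstable} if, for every finite $F\subset G$ and $r>0$, there is a non-perturbable asymptotic representation with
$\limsup_n\|\rho_n(s)-\sigma(s)\otimes 1_{k_n}\|<r$ for all $s\in F$.
\end{definition}

\begin{theorem}\label{thm:local}
The fundamental group of every closed hyperbolic $3$-manifold has an unstable representation.
\end{theorem}

The winding numbers attached to classes in $H_2(G;\Z)$ are locally constant and vanish on representations. Thus we obtain:

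\begin{corollary}
Every closed hyperbolic $3$-manifold group has a non-perturbable asymptotic representation all of whose winding numbers vanish.
\end{corollary}

Willett \cite[\S7.3]{Wi} suggested that this might happen for many groups with a three-dimensional classifying space. We make no claim about cusped manifolds, lattices with torsion, or higher dimensions.

The proof has three parts.
\begin{itemize}
\item If a twisted cup product form is definite, then all finite dimensional representations near a given reducible one are reducible, uniformly in the dimension. In a suitable finite cover of $M$ we find a large submanifold with this property.
\item Bending along a surface in its complement produces two projections whose angle must commute \emph{exactly} with two given group elements. This contradicts the signature obstruction of Davidson \cite{Da} and Choi \cite{Ch} for almost commuting triples of matrices.
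\item To return from the cover to $M$, we twist by a generic character. We show that the twisted representation has no cohomology against its conjugates, so that nearby representations of $\pi_1(M)$ are still induced.
\end{itemize}
The use of twisted cup products to study deformations of reducible representations is classical; see for instance \cite{Kl}. The geometric arguments rely on the work of Agol \cite{Ag}, Wise \cite{Wise}, Kahn and Markovic \cite{KM}, Herrmann \cite{He} and Kielak \cite{Ki}.

Section~\ref{sec:proj} contains the perturbation lemmas. Sections~\ref{sec:cut} and~\ref{sec:fi} deal with the passage to finite covers. The bending surface and the definite submanifold are constructed in Sections~\ref{sec:bend} and~\ref{sec:def}. The two theorems are proved in Section~\ref{sec:proof}.

\section{Invariant projections}\label{sec:proj}

\begin{lemma}\label{lem:split}
Let $G$ be finitely presented, with finite generating set $S$. Let $\sigma_1,\sigma_2$ be finite dimensional unitary representations and $V=\Hom(\sigma_2,\sigma_1)$. Assume that $H^0(G;V)=0$ and that one of the following holds.
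\begin{itemize}
\item[(a)] $H^1(G;V)=0$.
\item[(b)] The $\sigma_i$ are characters, and for some $c\in H_2(G;\R)$ the hermitian form $i\langle x\cup\bar x,c\rangle$ on $H^1(G;V)$ is definite.
\end{itemize}
Then there are $r,C>0$ with the following property. Let $k\geq1$, let $\pi$ be a unitary representation within $r$ of $(\sigma_1\oplus\sigma_2)\otimes1_k$ on $S$, and let $P$ be the projection onto the first summand. Then $\pi$ commutes with a projection $P'$ such that
\[\|P'-P\|\le C\max_{s\in S}\|[\pi(s),P]\|.\]
\end{lemma}

\begin{proof}
Write $\pi=\left(\begin{smallmatrix}a&b\\ b'&d\end{smallmatrix}\right)$ and $x(g)=b(g)\sigma_2(g)^{-1}\in V\otimes M_k$. Let $\delta_0,\delta_1$ be the differentials of the cochain complex, with coefficients in $V$, of a finite presentation on $S$. We tensor these fixed maps with the identity of $M_k$, so all constants are independent of $k$. Norms of $x$ refer to $x|_S$.

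Conjugation by $\exp\left(\begin{smallmatrix}0&\xi\\-\xi^*&0\end{smallmatrix}\right)$ changes $x$ by $\pm\delta_0\xi$, up to a term with Lipschitz constant $O(r+\|\xi\|)$ in $\xi$. Since $\delta_0^*\delta_0$ is invertible, the contraction principle gives $\xi$ with $\|\xi\|\le C\|x\|$ such that $\delta_0^*x=0$ after conjugation. It remains to show that this forces $x=0$.

Let $\|\cdot\|_2$ be the unnormalized Hilbert--Schmidt norm. The identity $b(gh)=a(g)b(h)+b(g)d(h)$ gives $\|\delta_1x\|_2=O(r\|x\|_2)$. Hence, on any fixed finite subset of $G$, $x$ differs by $O(r\|x\|_2)$ from a cocycle $x_0$ with $\delta_0^*x_0=0$. In case (a) we have $x_0=0$, so $x=0$ if $r$ is small.

In case (b) put $\theta=\sigma_1\sigma_2^{-1}$ and $f(g)=\tr\log(\sigma_1(g)^{-1}a(g))$. We have $a(g)a(h)=a(gh)-b(g)b'(h)$ and $b'(h)=b(h^{-1})^*$. Thus, for $g,h$ in a fixed finite set,
\begin{align*}
f(g)+f(h)-f(gh)&=\tr\log\big(1-b(g)b'(h)a(gh)^{-1}\big)\\
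&=\theta(g)^{-1}\tr\big(x_0(g)x_0(h)^*\big)+O(r\|x\|_2^2).
\end{align*}
Evaluate on a cycle representing $c$. The left side gives $0$. The first term on the right gives the sum of $\langle y\cup\bar y,c\rangle$ over the $k^2$ entries $y$ of $x_0$. By definiteness, $\|x_0\|_2^2=O(r\|x\|_2^2)$. Again $x=0$.
\end{proof}

For $\La'\le\La$ of finite index and $g\in\La$, put $\Delta_g=\La'\cap g^{-1}\La'g$. For a representation $\chi$ of $\La'$, put $\chi_g(x)=\chi(gxg^{-1})$ on $\Delta_g$.

\begin{definition}
The inclusion $\La'\le\La$ is \emph{good} if, for each $g\in\La\setminus\La'$ and each finite dimensional representation $W$ of $\Delta_g$, there is $\chi$ in the identity component of $\Hom(\La',\C^*)$ with
$H^*(\Delta_g;W\otimes\chi\chi_g^{-1})=0$.
\end{definition}

Our groups have finite classifying spaces, so this vanishing is a Zariski open condition on $\chi$.

\begin{lemma}\label{lem:transfer}
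If $\La'\le\La$ is good and $\La'$ has an unstable representation, then so does $\La$.
\end{lemma}

\begin{proof}
Let $\sigma$ be unstable. Unitary characters are Zariski dense, so a single unitary $\chi$ works for $W=\Hom(\sigma_g,\sigma)$ and all nontrivial double cosets $\La'g\La'$. Write $\Ind(\sigma\chi)|_{\La'}=\sigma\chi\oplus\tau$. Mackey's formula and Shapiro's lemma give $H^*(\La';\Hom(\tau,\sigma\chi))=0$.

Let $(\rho_n)$ be non-perturbable and close to multiples of $\sigma$. Using fixed coset representatives, form the asymptotic representation $\Ind(\rho_n\chi)$. It is close to multiples of $\Ind(\sigma\chi)$, and its restriction to $\La'$ has $\rho_n\chi$ as a direct summand. Suppose it is perturbable to $(\pi_n)$. By Lemma~\ref{lem:split}(a), $\pi_n|_{\La'}$ has invariant projections asymptotic to the projections onto this summand. Then $(\rho_n)$ is perturbable, a contradiction. So $\Ind(\sigma\chi)$ is unstable.
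\end{proof}

\section{Cut systems}\label{sec:cut}

From now on $M=\HH/\G$ is closed and $M_\La=\HH/\La$. We use the following facts.
\begin{itemize}
\item[(F1)] $M$ is virtually fibered and $\G$ is virtually compact special. The profinite completion $\widehat\G$ is torsion free, because $\G$ is good in the sense of Serre. A finitely generated subgroup is either a virtual fiber or quasiconvex. Quasiconvex subgroups are virtual retracts, and are virtually compact special, hence virtually RFRS. See \cite{Ag,Wise,AFW}.
\item[(F2)] Products of finitely many quasiconvex subgroups are separable \cite{Mi}. Hence, if a quasiconvex $K$ misses finitely many translates of such products, so does some finite index subgroup containing $K$. In particular, compact subsets of $M_K$ embed in finite covers of $M$. Moreover $K$ is malnormal in some finite index subgroup \cite[Thm.~9.3]{HrW}.
\item[(F3)] Any two points of $\partial\HH$ are separated by the limit circle of a quasi-Fuchsian closed surface subgroup \cite{KM,BW}. There are finitely many conjugacy classes of closed surface subgroups of each genus \cite[Cor.~8.8.6]{Th}.
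\end{itemize}

\begin{definition}
A \emph{cut system} $\s$ consists of an orientable finite cover $M_{\G_\s}$ and disjoint co-oriented incompressible quasi-Fuchsian surfaces $F_1,\dots,F_4$ of equal genus in it. Their lifts to $\HH$ are called \emph{planes}. We require:
\begin{itemize}
\item[(i)] The stabilizers in $\G_\s$ of distinct planes intersect trivially, and the manifold $V$ obtained by cutting along the $F_i$ is connected.
\item[(ii)] Let the eight components of $\partial V$ be divided in any way into two sets $R_\pm$ of four. Then the sutured manifold $(V,R_+,R_-)$ is taut, that is, $R_\pm$ minimize the Thurston norm in $V$.
\end{itemize}
\end{definition}

Let $\beta:\G_\s\to\Z$ be dual to $\sum F_i$. Choose a $\beta$-equivariant function $h:\HH\to\R$ such that $h^{-1}(\Z)$ is the union of the planes. For $j\in\Z$, the components of
\[h^{-1}[j,j+1],\qquad h^{-1}[j-1,j+1],\qquad h^{-1}[j-1,j+2]\]
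are called \emph{pieces}, \emph{switches} and \emph{blocks}, respectively. Each piece $\widetilde V$ is a \emph{middle piece} of a unique block $\widetilde Y$. The quotient $Y$ of a block by its stabilizer is a union of three copies of $V$.

\begin{lemma}\label{lem:exist}
For every geodesic $\ell$ in $\HH$ there is a cut system with three consecutive planes, at heights $j-1,j,j+1$, whose limit circles all separate the endpoints $\ell^\pm$.
\end{lemma}

\begin{proof}
Choose orientation preserving $\gamma_n\in\G$ which move a base point towards $\ell^+$ at bounded distance from $\ell$, and such that $\gamma_n^{-1}\ell$ converges. Let $Q$ be a quasi-Fuchsian group, of genus $g_0$, whose circle separates the endpoints of the limit geodesic. For large $n$ the circle of $\gamma_nQ\gamma_n^{-1}$ separates $\ell^\pm$, and these circles shrink to $\ell^+$.

Take four of these conjugates, with $n_1\ll\dots\ll n_4$. By Klein's combination theorem they generate a convex cocompact free product, each new factor being inserted in a small disc about $\ell^+$. The point $\ell^+$ stays in the domain of discontinuity, because $\gamma_n^{-1}\ell^\pm$ converge to opposite sides of the circle of $Q$. A compact core consists of four products $F_i\times I$, consecutive ones being joined by a $1$-handle. Add Schottky generators, that is, further $1$-handles, until the complement of $\bigcup F_i$ in the core is connected. Call the resulting group $K$.

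By (F3) there is $D$ such that every quasi-Fuchsian subgroup of genus at most $4g_0$ is generated by elements that move any given point of its convex hull by at most $D$. By (F2) choose $\G_\s\ge K$ such that:
\begin{itemize}
\item the core embeds in $M_{\G_\s}$, and $K$ is malnormal in $\G_\s$;
\item every element of $\G_\s$ moving a point of the hull of $K$ by at most $D$ lies in $K$.
\end{itemize}
Then (i) holds. Co-orienting the $F_i$ along $\ell$ gives the three planes.

For (ii), let $S$ be an incompressible norm minimizing surface homologous to $R_+$. Its components are quasi-Fuchsian of genus at most $4g_0$. Pair the components of $R_+$ with those of $R_-$, and join each pair by an arc in the core. Such an arc lifts to an arc from a plane $P$ to a plane $P'$, and it has intersection number $\pm1$ with $S$. So some lift $\widetilde S$ of a component of $S$ separates $P$ from $P'$.

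The open discs at infinity behind $P$ and $P'$ contain limit points of $K$. Hence the hull of the circle of $\widetilde S$ meets the hull of $K$, and so the stabilizer of $\widetilde S$ lies in $K$. Being one-ended, it lies in a conjugate of some $\pi_1F_i$. Thus $\widetilde S$ has the same circle as a plane, and this plane can only be $P$ or $P'$. By (i), the four pairs give four distinct components of $S$, each of genus at least $g_0$. Hence $R_+$ is norm minimizing, and so is $R_-$.
\end{proof}

\begin{lemma}\label{lem:eta}
Fix a cut system, a middle piece $\widetilde V\subset\widetilde Y$, and a partition $R_\pm$ as in (ii). There are a finite index subgroup $Y'\le\pi_1Y$ and $\eta\in H^1(Y';\Z)$ such that:
\begin{itemize}
\item[(a)] $\eta$ vanishes on the stabilizers in $Y'$ of the boundary planes of $\widetilde Y$;
\item[(b)] for each finite cover $(V',R'_-)$ of $(V,R_-)$ with $\pi_1V'\le Y'$, and each finite dimensional representation $W$ of $\pi_1V'$, we have $H^*(V',R'_-;W\otimes z^\eta)=0$ for generic $z\in\C^*$.
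\end{itemize}
\end{lemma}

\begin{proof}
By tautness, all $\ell^2$-Betti numbers of $(V,R_-)$ vanish \cite[Thm.~1.1]{He}. The group $\pi_1V$ is virtually RFRS. So by \cite[Thm.~5.2]{Ki} there are a finite index subgroup $V_0\le\pi_1V$ and $\eta_0\in H^1(V_0;\Z)$ such that the chain complex of the pair is acyclic over the Novikov rings of $\pm\eta_0$. These rings act on $W\otimes\C((z^{\pm1}))$, also after passing to further finite covers. This gives the vanishing in (b) for $\eta_0$.

By (i), the boundary groups of $Y$ form a malnormal quasiconvex family in $\pi_1Y$, and $\pi_1V$ meets their conjugates trivially. Kill deep finite index normal subgroups of the boundary groups. By the malnormal special quotient theorem \cite{Wise}, this can be done so that the quotient is hyperbolic and virtually compact special. By \cite[\S4]{AGM}, $\pi_1V$ embeds in the quotient as a quasiconvex subgroup. Thus a finite index subgroup of the quotient retracts onto $V_0$ \cite{HaW}. Let $Y'$ be its preimage, and let $\eta$ be the pullback of $\eta_0$. Since the boundary groups have finite image, (a) holds.
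\end{proof}

The \emph{wall} of a switch is the union of the planes at its middle height. The planes are dual to a tree. So a wall divides $\HH$ into two sides: the upper half of the switch with everything attached to it, and the lower half with everything attached to it. The interior of a switch is connected and misses the other walls of $\s$. Hence the walls of $\s$ are pairwise nested. Their stabilizers are quasiconvex of infinite index, by (F1).

Call $w\in\G_\s$ \emph{$\s$-elliptic} if it stabilizes a block. An element that stabilizes a switch is elliptic.

\begin{lemma}\label{lem:ell}
If $w$ is $\s$-elliptic, there is $x\in\HH$ such that no wall of $\s$ separates $x$ from $wx$.
\end{lemma}

\begin{proof}
Take $x$ in a middle piece of the block, and join it to $wx$ inside the block. Each excursion of this path into the top or bottom layer leaves and returns through the same wall.
\end{proof}

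\begin{notation}\label{not:X}
By Lemma~\ref{lem:exist}, every geodesic is cut by a wall of some cut system. The compactness argument of Bergeron and Wise \cite[Thm.~1.4]{BW} gives a finite $\G$-invariant set $\mathfrak S$ of cut systems whose walls cut every geodesic. The group $\G$ acts properly and cocompactly on the dual CAT(0) cube complex $X$. The hyperplanes of $X$ are the walls, and hyperplanes of the same system do not cross.

Fix a finite index normal subgroup $\G_0\le\G$ such that $X/\G_0$ is special \cite{Ag}, and such that for all $\s\in\mathfrak S$,
\[\G_0\le\G_\s,\qquad \beta(\G_0)\subset4\Z,\qquad \G_0\cap\pi_1Y\le Y'\]
for each of the groups $Y'$ in Lemma~\ref{lem:eta}.

For $\La\le\G_0$ of finite index, let $A(\La)$ be the right-angled Artin group generated by the hyperplanes of $X/\La$. Reading the labels along paths from a base vertex embeds $\La$ in $A(\La)$ as a virtual retract \cite{HaW}. For a finitely generated group $A$, let $A^{(m)}$ be the intersection of the kernels of all homomorphisms to the symmetric group $S_m$. These subgroups are fully invariant, and cofinal among the finite index subgroups.
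\end{notation}

\section{Passing to finite index subgroups}\label{sec:fi}

All subgroups denoted by the letter $\La$ have finite index in $\G$.

\begin{proposition}\label{prop:vanish}
Let $\La\le\G_0$ and $g\in\G_0$. Suppose that for some $\s\in\mathfrak S$ the coset $\La g$ contains no $\s$-elliptic element. Put $\Delta=\La\cap g^{-1}\La g$. Then, for each finite dimensional representation $W$ of $\Delta$, a generic $\chi$ in the identity component of $\Hom(\La,\C^*)$ satisfies $H^*(\Delta;W\otimes\chi\chi_g^{-1})=0$.
\end{proposition}

\begin{proof}
Assign distinct integers to the $\La$-orbits of switches. Give each plane the integer of the switch whose wall contains it, with sign $+$ over $F_1,F_2$ and sign $-$ over $F_3,F_4$. These weights define a class $\varphi\in H^1(\La;\Z)$.

By hypothesis, $g$ moves each switch to a different $\La$-orbit. So the class $\varphi-\varphi_g$ on $\Delta$ is given by \emph{nonzero} weights on all planes. Co-orient the planes by the signs of these weights. The lower boundary planes of a piece lie in a single wall, and so do the upper ones. Hence each piece $V_i$ of $M_\Delta$ inherits a division of its boundary that is pulled back from a partition as in (ii). Let $R_i$ be the inward part.

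We claim that, for each $i$, some $\chi$ satisfies
\begin{equation}\label{eq:piece}
H^*(V_i,R_i;W\otimes\chi\chi_g^{-1})=0.
\end{equation}
Lift $V_i$ to a middle piece $\widetilde V\subset\widetilde Y$, and take the corresponding class $\eta$ from Lemma~\ref{lem:eta}. As $\beta(\G_0)\subset4\Z$, any two $\G_0$-translates of $\widetilde Y$ are equal or disjoint. So the quotient of $\widetilde Y$ by its $\La$-stabilizer embeds in $M_\La$. By Lemma~\ref{lem:eta}(a), $\eta$ extends by zero to a class on $M_\La$. By hypothesis $g\widetilde Y$ is not a $\La$-translate of $\widetilde Y$, so $\eta_g$ vanishes on $V_i$. Thus $\chi=z^\eta$ satisfies \eqref{eq:piece} for generic $z$.

Since \eqref{eq:piece} is Zariski open, one $\chi$ satisfies it for all $i$. Now replace $\chi$ by $\chi s^\varphi$, with $s\in\C^*$. This does not change the local system on the pieces. It multiplies the gluing map across a surface of weight $a$ by $s^a$. After rescaling, the Mayer--Vietoris map from the cochains of the pieces to those of the surfaces becomes, on each surface, the restriction from one side minus $s^{|a|}$ times the restriction from the other side. At $s=0$ its cone computes $\bigoplus_iH^*(V_i,R_i;W\otimes\chi\chi_g^{-1})=0$. So the cone is acyclic for all small $s$.
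\end{proof}

Call an inclusion $\La'\le\La$ of subgroups of $\G_0$ \emph{admissible} if, for each $g\in\La\setminus\La'$, there is $\s\in\mathfrak S$ such that $\La'g$ contains no $\s$-elliptic element. Admissible inclusions are good, by Proposition~\ref{prop:vanish}. They remain admissible when both terms are intersected with a third subgroup.

\begin{lemma}\label{lem:verbal}
Let $\La\le\G_0$, and let $B$ be obtained from $A(\La)$ by killing some, possibly none, of the generators. Then the inclusion $\ker(\La\to B/B^{(m)})\le\La$ is admissible.
\end{lemma}

\begin{proof}
For a generator $v$ of $B$, the retraction that kills $v$ induces an endomorphism $r_v$ of $B/B^{(m)}$. Suppose that $x\in B/B^{(m)}$ is the image of an $\s$-elliptic element for every $\s$. By Lemma~\ref{lem:ell}, for every $v$ the element $x$ is conjugate to a word not involving $v$. So $x$ is conjugate to $r_v(x)$. Applying all the $r_v$ in succession shows that $x$ is conjugate to $1$.
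\end{proof}

Call a subgroup \emph{accessible} if it is joined to $\G$ by a finite chain of good inclusions.

\begin{proposition}\label{prop:access}
For $\La\le\G_0$ and all large $m$, the subgroup $\La\cap A(\La)^{(m)}$ is accessible.
\end{proposition}

\begin{proof}
Put $\G_l=\G_0\cap A(\G_0)^{(l)}$ for $l\geq1$. The group $\G$ acts on $X/\G_0$, and hence on $A(\G_0)$ by automorphisms. So the $\G_l$ are normal in $\G$. They are cofinal because $\G_0$ is a virtual retract of $A(\G_0)$.

For large $l$, all elements of prime order in $\G/\G_l$ lie in $\G_0/\G_l$. Otherwise their orders would divide $[\G:\G_0]$, and a limit of them would be a nontrivial torsion element of $\widehat\G$. Fix such an $l$ with $\G_l\le\La$.

We show that $\G_l\le\G$ is good. Let $g\notin\G_l$, and let $W$ be given. Some power $g^k$ lies in $\G_0\setminus\G_l$. By Lemma~\ref{lem:verbal} and Proposition~\ref{prop:vanish}, there is $\chi$ with $W\otimes\chi\chi_{g^k}^{-1}$ acyclic. The character $\chi'=\chi\chi_g\cdots\chi_{g^{k-1}}$ satisfies $\chi'(\chi'_g)^{-1}=\chi\chi_{g^k}^{-1}$, as required.

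For large $m$ we have $\La\cap A(\La)^{(m)}\le\G_l$. This inclusion is admissible by Lemma~\ref{lem:verbal}.
\end{proof}

\begin{lemma}\label{lem:tower}
Let $K\le\La\le\G_0$, where $K$ preserves a convex subcomplex $Z\subset X$ containing the base vertex $y_0$. Let $S$ be the set of generators of $A(\La)$ represented by hyperplanes crossing $Z$. Suppose that $K=\La\cap\langle S\rangle$. Then $K$ is the intersection of a chain $\La=\La^0\ge\La^1\ge\cdots$ of admissible inclusions.
\end{lemma}

\begin{proof}
Let $B$ be obtained by killing $S$, and put $\La^1=\ker(\La\to B/B^{(m)})$. This subgroup contains $K$ and satisfies the hypothesis again. For $w\in\La\setminus K$, count the edges with label in $S$ on a geodesic from $y_0$ to $wy_0$. We show that, for large $m$, either $w\notin\La^1$ or this count drops on passing to $\La^1$. The lemma follows by iterating, treating the first $j$ elements of $\La\setminus K$ at step $j$.

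If $w$ is nontrivial in $B$, the first alternative holds. Otherwise $w$ is the product of the elements $us^{\pm1}u^{-1}$, where $s^{\pm 1}$ runs over its letters from $S$ and $u$ is the word formed by the preceding letters outside $S$. Since $w\notin\langle S\rangle$, one such $u$ lies outside the subgroup $B_s\le B$ generated by the neighbours of $s$. As $B_s$ is a retract, the same holds in $B/B^{(m)}$ for large $m$.

Send each vertex of $X$ to the image in $B/B^{(m)}$ of the label of a path to it from $y_0$. This map is $\La^1$-invariant and is trivial on $Z$. Along the hyperplane dual to our letter it takes values in the image of $uB_s$. So no $\La^1$-translate of that hyperplane crosses $Z$.
\end{proof}

\section{A surface to bend along}\label{sec:bend}

\begin{proposition}\label{prop:N}
There is a subgroup $\La_0\le\G_0$ such that $M_0=M_{\La_0}$ fibers, with primitive fibered class $\psi$, and contains a compact connected submanifold $N$ with the following properties.
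\begin{itemize}
\item[(a)] $\pi_1N$ embeds in $\G$ as a quasiconvex subgroup $K_0$ of infinite index, and $\psi$ is nonzero on each component of $\partial N$.
\item[(b)] There are a closed connected two-sided surface $\Sigma\subset\operatorname{int}N$ and $\eta\in H^1(N,\partial N;\R)$ such that $\psi+\eta$ vanishes on $\Sigma$.
\item[(c)] There is a product $H\times[-1,1]\subset N$, with $H$ a connected surface, that meets $\Sigma$ in $H\times\{0\}$. Moreover $H\times\{\pm1\}\subset\partial N$, and $H_1(H;\R)\to H_1(M_0;\R)$ has rank at least $2$.
\end{itemize}
\end{proposition}

\begin{proof}
The three properties pass to elevations in finite covers, so we need not arrange $\La_0\le\G_0$ at the outset.

Take an orientable fibered cover $M_1$ containing an embedded quasi-Fuchsian surface $O$ with malnormal fundamental group. The fibered class $\psi$ is nonzero on every closed quasi-Fuchsian surface, since such a surface is not a virtual fiber. Cut $M_1$ along $O$ and represent $\psi$ there by an incompressible, boundary-incompressible surface. Let $H$ be a component with nonempty boundary $c_1,\dots,c_m$. Then $\psi$ vanishes on $H$. By malnormality there are no essential annuli, so $\chi(H)<0$.

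Let $P_j$ be the conjugate of $\pi_1O$ that contains $c_j$. By boundary-incompressibility, $P_j\cap\pi_1H=\langle c_j\rangle$. The group $\pi_1M_1$ is hyperbolic relative to $\pi_1O$. We use the following theorem of Mart\'{\i}nez-Pedroza \cite[Thm.~1.1]{MP}. Let $Q$ be relatively quasiconvex and $P$ maximal parabolic. If $Q\cap P\le P'\le P$ and all elements of $P'\setminus Q$ are long enough, then $Q*_{Q\cap P}P'$ embeds with relatively quasiconvex image. Moreover, its parabolic subgroups are conjugate in it into the factors.

Start with $Q=\pi_1H$ and attach, in succession, deep finite index subgroups $P'_j\le P_j$ containing $c_j$. The statement about parabolic subgroups shows that the current group still meets the next $P_j$ in $\langle c_j\rangle$. We may assume that $c_j$ is nonseparating in the cover $O_j$ of $O$ defined by $P'_j$. The resulting group $K_1$ is the fundamental group of $H\cup O_1\cup\dots\cup O_m$. It is quasiconvex by (F1), and $H_1(H)$ injects into $H_1(K_1)$.

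The same statement about parabolic subgroups shows that this $2$-complex embeds in $M_{K_1}$. Its regular neighbourhood $C$ is a book of $I$-bundles with three pages at each binding, so $\partial C$ is incompressible. Write $\partial C=\partial_-\sqcup\partial_+$, where $\partial_-$ consists of the copies of the $O_j$ on the sides facing away from $H$. Extend $H$ across the $O_j\times I$ to a properly embedded surface $H^+\subset C$ with boundary in $\partial_-$.

By (F1) and (F2), there is a finite cover $M_0$ of $M_1$ in which $C$ embeds and which has a retraction $r:M_0\to C$. Make $r$ transverse to $H^+$ without changing it on $C$. Let $\Sigma$ be the component of $r^{-1}(H^+)$ that contains $H^+$. It misses $\partial_+$.

Cut $M_0$ along $\partial_+$, and let $N$ be the component containing $C$. Then (a) follows from (F1), and (c) holds with the thickening of $H$ in $C$. The class $r^*(\psi|_C)$ vanishes on $\Sigma$ and agrees with $\psi$ on $\partial_+$. Its difference with $\psi$ gives $\eta$.
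\end{proof}

\section{Definite cup products}\label{sec:def}

\begin{proposition}\label{prop:def}
There are an accessible subgroup $\La'\le\La_0$, an elevation $N'$ of $N$ to $M'=M_{\La'}$, and a unitary character $\theta=e^{i\tau\psi}\chi$ of $\La'$, with $\chi$ trivial on $\pi_1N'$, with the following property. For each component $E_0$ of $E=M'\setminus\operatorname{int}N'$, we have $H^0(E_0;\theta)=0$, and for some $c\in H_2(E_0;\R)$ the form $i\langle x\cup\bar x,c\rangle$ is definite on $H^1(E_0;\theta)$.
\end{proposition}

The proof occupies this section. We first express the cup product as the derivative of a linking number.

Let $M'$ be a finite cover of $M_0$, let $N'$ be an elevation of $N$, and let $\theta=z^\psi\chi$ with $\chi$ trivial on $\pi_1N'$. Since $\psi$ is fibered, $H^*(M';\theta)=0$ for generic $z$. Then
\[H^1(E;\theta)\cong H^2(M',E;\theta)\cong H_1(N';z^\psi).\]
Let $d$ be the generic dimension of this space.

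Take disjoint $1$-cycles $c,c'$ in $N'$ with coefficients in $z^\psi$ and $z^{-\psi}$. Let $j,j'$ be dual $2$-forms, and solve $dy=j$ and $dy'=j'$ on $M'$. Put $\lk(c,c')=\int y\wedge j'$. Now vary $\chi$ in the direction of a closed $1$-form $\varphi$ that vanishes on $N'$. Then $d\dot y=-\varphi\wedge y$, and integration by parts gives
\begin{equation}\label{eq:flux}
\partial_\varphi\lk(c,c')=-\int_E\varphi\wedge y\wedge y'.
\end{equation}

Let $c_\alpha$ and $c'_\beta$ be bases of the two homology groups, with Laurent polynomial coefficients. It suffices to find an accessible $\La'$ and real classes $\varphi_1,\dots,\varphi_{d^2}$ vanishing on $N'$ such that
\begin{equation}\label{eq:jac}
\det\big(\partial_{\varphi_l}\lk(c_\alpha,c'_\beta)\big)_{l,(\alpha,\beta)}\not\equiv0
\end{equation}
as a rational function of $(z,\chi)$. Indeed, this function is then nonzero at a generic unitary point. There, by \eqref{eq:flux}, the forms $i\int\varphi_l\wedge y\wedge\bar y$ span all hermitian forms on $H^1(E;\theta)$. So one real combination of them is positive definite. The vanishing of $H^0$ follows from Proposition~\ref{prop:N}(a).

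\subsection*{The suspension flow}
Write $\HH=\mathcal O\times\R$, where $\mathcal O$ is the universal cover of the fiber and the lines $\{x\}\times\R$ are the flow lines of the pseudo-Anosov suspension. An element $w\in\La_0$ raises heights by $\psi(w)$, and it acts on $\mathcal O$ preserving the stable and unstable foliations. Flow lines are uniform quasigeodesics. The forward rays issuing from a stable leaf $\ell$ have a common endpoint $e(\ell)\in\partial\HH$, which depends continuously on $\ell$. Backward rays from unstable leaves behave in the same way. We refer to \cite{FLP} for pseudo-Anosov maps.

\begin{lemma}\label{lem:dense}
If $Q\le\G$ is quasiconvex of infinite index, then the leaves $\ell$ with $e(\ell)$ outside the limit set of $Q$ form an open dense set, in each foliation.
\end{lemma}

\begin{proof}
Fix a segment transverse to the stable foliation. The rays from it that end in the limit set of $Q$ stay in a fixed neighbourhood of the hull of $Q$. By (F2), the closure of this neighbourhood does not map onto some finite cover of $M_0$. But the forward orbit of the segment is dense in that cover. The unstable case is symmetric.
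\end{proof}

Call a nonsingular leaf \emph{free} if its endpoint is outside the limit set of $K_0$.

We next choose a nonsingular periodic point $p\in\mathcal O$, and $g\in\La_0$ fixing it with $\psi(g)>0$, such that no power of $g$ stabilizes a hyperplane of $X$. To do so, fix a small open set in $\mathcal O\times\{0\}$. Only finitely many hyperplane limit sets can contain both ends of a flow line through it. By Lemma~\ref{lem:dense} and the density of periodic points, we can choose $p$ in this set with forward endpoint outside them. It follows that a hyperplane stays within a given distance of the axis of $g$ only for a bounded time.

Fix a small rectangle $B$ centred at $(p,0)$, away from the singular orbits. Choose a point $x_0$ on a stable separatrix, so near a singular orbit that its forward orbit misses $\La_0B$. Choose $x_0'$ on an unstable separatrix in the same way, for the backward orbit. After an isotopy, both points lie in the lift $\widetilde N$ of $N$ preserved by $K_0$. For each generator $s$ of $K_0$, fix paths in $\widetilde N$ from $x_0$ to $sx_0$ and from $x'_0$ to $sx'_0$, in general position.

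We work over $\C((z))$. Let $K'\le K_0$ have finite index. Twisted cycles for $K'$ can be written
\[c=\sum_{k\in K'}z^{-\psi(k)}kc_0,\qquad c'=\sum_{k\in K'}z^{\psi(k)}kc'_0,\]
where $c_0$ and $c_0'$ are finite combinations of $K_0$-translates of the fixed paths. Intersection numbers in $\mathcal O$ define series $c\cdot\ell$ and $\ell'\cdot c'$, for free stable leaves $\ell$ and free unstable leaves $\ell'$.

These series converge. Indeed, if $c_0$ crosses $k\ell$, then a flow ray from $c_0$ to $ke(\ell)$ passes near $kx_0$, so that $\psi(k)\ge\ep|k|-C$. For the same reason, $\sum_kz^{\psi(k)}(\ell'\cdot k\ell)$ converges.

\begin{lemma}\label{lem:observe}
There is a finite set $\mathcal L$ of free stable leaves such that, for every finite index $K'\le K_0$, the functionals $c\mapsto c\cdot k\ell$, with $k\in K_0$ and $\ell\in\mathcal L$, separate the points of $H_1(K';z^\psi)$. This persists under small perturbations of the leaves. The same holds for unstable leaves and the cycles $c'$.
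\end{lemma}

\begin{proof}
Let $T$ be the $\R$-tree of stable leaves. Let $C_0$ be the free abelian group on its points, and $C_1$ the group generated by oriented segments modulo subdivision. The sequence $0\to C_1\to C_0\to\Z\to0$ is exact. A nontrivial point stabilizer is cyclic with $\psi\ne0$, so it has no twisted first homology. Therefore $H_1(K';z^\psi)$ embeds in the twisted coinvariants of $C_1$, by sending $c$ to the projection of $c_0$.

Take a Markov partition whose stable boundary contains initial segments of all stable separatrices, and lift it to each integer height. Each rectangle $R$ projects to a segment $I_R\subset T$. This segment is the sum of the segments of the children of $R$, which are the rectangles at the next height overlapping $R$. The fixed paths join points on singular leaves, so they project to finite sums of segments $I_R$.

Chains of successive children follow flow lines. So there is a neighbourhood $U$ of the hull of $K_0$ with the following property. Start a chain at a $K_0$-translate of one of the rectangles just used. If $R$ is its first rectangle outside $U$, then $e(I_R)$ misses the limit set of $K_0$. Call such an $R$ an exit. The exits, and the rectangles in $U$, form finitely many $K_0$-orbits.

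In the coinvariants, normalize $I_R$ by $z^{-\mathrm{height}(R)}$. Then $R$ equals $z$ times the signed sum of its children. A matrix of the form $1-zA$, with $A$ constant, is invertible. Hence $c$ is equal to a combination of exits.

The group $K_0$ acts freely and properly on its domain of discontinuity. So each exit segment overlaps only finitely many others. After subdividing, we get finitely many segments $J_\alpha$, independent of $K'$, such that distinct $K_0$-translates of them share at most a point and every exit segment is a sum of such translates. Choose a nonsingular leaf $\ell_\alpha$ inside each $J_\alpha$. Up to a unit, $c\cdot k\ell_\alpha$ is the coefficient of $kJ_\alpha$ in $c$. This proves the lemma.
\end{proof}

Let $\mathcal L$ and $\mathcal L'$ be the stable and unstable sets given by the lemma. Any two nonsingular leaves are joined by a chain of successively crossing leaves. By Lemma~\ref{lem:dense}, the intermediate leaves can be taken free. So we may enlarge $\mathcal L$ and $\mathcal L'$ to finite sets with at least two elements each, and \emph{mark} finitely many $K_0$-orbits of crossings, so that the graph of marked crossings among the $K_0$-translates of $\mathcal L\cup\mathcal L'$ is connected.

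\subsection*{A free product}
Let $I=\mathcal L\times\mathcal L'$. Translates of a leaf are dense. So for each $i=(\ell,\ell')\in I$ we can choose $a_i,b_i\in\La_0$ such that the stable leaf $\ell_i$ through $a_ip$ is close to $\ell$, and the unstable leaf $\ell_i'$ through $b_i^{-1}p$ is close to $\ell'$. We take them so close that Lemma~\ref{lem:observe} and the marked crossings persist. We also arrange that the points $e(\ell_i)$ and $e(\ell'_i)$ lie in pairwise distinct $K_0$-orbits. Put
\[t_i=a_ig^{2n}b_i.\]
For large $n$, Klein's theorem shows that $K=\langle K_0,t_i:i\in I\rangle$ is quasiconvex, and is the free product of $K_0$ and the groups $\langle t_i\rangle$. Its normal forms trace quasigeodesics whose constants do not depend on $n$.

Let $\lambda(c_0,wc'_0)$ be the signed number of forward flow segments from $c_0$ to $wc'_0$.

\begin{lemma}\label{lem:factor}
Let $n$ be large and $w\in K\setminus K_0$. If the normal form of $w$ contains some $t_i^{-1}$, then $\lambda(c_0,wc'_0)=0$. If $w=k_0t_{i_1}k_1\cdots t_{i_m}k_m$, then
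\[\lambda(c_0,wc'_0)=\pm\,(c_0\cdot k_0\ell_{i_1})\prod_{l=1}^{m-1}(\ell'_{i_l}\cdot k_l\ell_{i_{l+1}})\,(\ell'_{i_m}\cdot k_mc'_0),\]
with a sign depending only on $i_1,\dots,i_m$.
\end{lemma}

\begin{proof}
By linearity we may take $c_0$ and $c'_0$ among the fixed paths. A flow segment from $c_0$ to $wc'_0$ follows the normal form of $w$ at a distance bounded independently of $n$. Along a letter $t_i^{-1}$ its height would have to drop by about $2n\psi(g)$. This proves the first claim.

For the second, let $B_1=k_0a_{i_1}g^nB$. Every flow segment from $c_0$ to $wc_0'$ follows the flow line through the centre of $B_1$ for a long time before and after the height of $B_1$. So it passes through $B_1$. In the same way, all flow segments from $c_0$ to $B_1$ arrive close to the unstable midline of $B_1$. All flow segments from $B_1$ to $wc'_0$ start close to its stable midline.

The endpoints of $c_0$ do not flow forward into $B_1$, and those of $wc'_0$ do not flow backward into it. Hence the count is the product of two crossing numbers: that of $c_0$ with the stable midline, and that of $wc'_0$ with the unstable midline. The same shadowing argument shows that the midlines carry all the crossings with the full leaves $k_0\ell_{i_1}$ and $k_0t_{i_1}\ell'_{i_1}$.

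Now repeat the argument for the next letter, with the unstable midline of $B_1$ in place of $c_0$. Its endpoints leave the central flow line after a bounded time, so they do not reach the next rectangle.
\end{proof}

\subsection*{Choice of the cover}
Let $Z_0\subset X$ be a convex $K_0$-cocompact subcomplex containing the base vertex $y_0$ \cite{Hag}. Let $v$ be a hyperplane separating the endpoints of $g$, say of the system $\s_0$, and put $v_i=a_ig^nv$. Hyperplanes are uniformly quasiconvex, and they follow the axis of $g$ only for a bounded time. So, for large $n$, the hyperplane $v_i$ comes near the normal form paths only at the middle of the letter $t_i$. We fix $n$ so large that:
\begin{itemize}
\item[($\alpha$)] for $w\in K$, the $K$-translates of the $v_i$ separating $y_0$ from $wy_0$ correspond, in order, to the letters $t_i^{\pm1}$ of the normal form of $w$;
\item[($\beta$)] no hyperplane crosses both some $v_i$ and a $K$-translate of $Z_0$.
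\end{itemize}

Let $Z\supset Z_0$ be convex and $K$-cocompact. By (F2) and ($\beta$), there is $\La_1$ with $K\le\La_1\le\La_0$ such that:
\begin{enumerate}
\item $wZ\cap Z=\emptyset$ for $w\in\La_1\setminus K$;
\item among the hyperplanes dual to edges that meet $Z$, those which are $\La_1$-equivalent are $K$-equivalent;
\item no $\La_1$-translate of a hyperplane crossing $Z_0$ crosses any $v_i$.
\end{enumerate}
Take $m$ large, so that $\La_2=\La_1\cap A(\La_1)^{(m)}$ is accessible by Proposition~\ref{prop:access}. Put $K_2=K\cap\La_2$ and $K'=K_0\cap\La_2$. By (1) and (2), Lemma~\ref{lem:tower} applies to $K_2\le\La_2$. It gives an admissible chain $(\La^j)$ starting at $\La_2$, with intersection $K_2$.

Let $\mathcal G$ be the quotient by $K_2$ of the Bass--Serre tree of $K$. It is a finite graph with a base vertex $o$, and its edges are directed by the letters $t_i$. An edge leaving $o$ carries a leaf $k\ell_i$, with $k\in K'\backslash K_0$, and hence a functional on the cycles $c$. An edge entering $o$ similarly carries a functional on the cycles $c'$.

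Fix a directed loop $\pi$ at $o$, and sum $z^{\psi(w)}\lambda(c_0,wc_0')$ over the $w\in K_2$ with edge path $\pi$. The syllables $k_l$ then range independently over cosets of $K'$. By Lemma~\ref{lem:factor} the sum is
\begin{equation}\label{eq:amp}
\kappa(\pi)\cdot(\text{first edge functional})(c)\cdot(\text{last edge functional})(c').
\end{equation}
Here $\kappa(\pi)$ is a signed power of $z$ times a product of series $\sum_{k\in k_lK'}z^{\psi(k)}(\ell'_i\cdot k\ell_j)$, one for each pair of consecutive edges.

Call a pair of consecutive edges \emph{marked} if its series contains a marked crossing. Only finitely many crossings occur below any given power of $z$. So, for $m$ large, the marked crossing is the only lowest term of its series. Thus $\kappa(\pi)\neq0$ whenever all consecutive pairs in $\pi$ are marked.

The marked pairs define a directed graph whose vertices are the edges of $\mathcal G$. It is a finite cover of a directed graph on $I$. The latter is strongly connected, because $I=\mathcal L\times\mathcal L'$ and every leaf occurs in a marked crossing. So each connected component of the cover is strongly connected. The graph of marked crossings is connected, so all edges at $o$ lie in one component. Hence \emph{any edge leaving $o$ can be joined to any edge entering $o$ by a loop $\pi$ with $\kappa(\pi)\ne0$.}

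By Lemma~\ref{lem:observe} and \eqref{eq:amp}, there are therefore $d^2$ loops $\pi_1,\dots,\pi_{d^2}$ whose bilinear forms \eqref{eq:amp} are linearly independent. Every edge has at least two marked successors and two marked predecessors. So we may lengthen these loops, keeping their first and last edges, until they branch from each other within their first thirds and merge only within their last thirds.

Take a wedge of $d^2$ circles modelled on the $\pi_l$, and identify their common initial segments and their common terminal segments. This gives a directed graph $\Phi$ immersed in $\mathcal G$. Its directed loops of first return are exactly the $\pi_l$, and each $\pi_l$ has an edge $e_l$ that belongs to no other.

Let $F$ be the free group on the $\La_2$-orbits of the hyperplanes in $\bigcup_i\La_1v_i$. These hyperplanes all belong to $\s_0$, so they do not cross. Recording the crossings with them defines a homomorphism $q:\La_2\to F$. By ($\alpha$) and (2), $q|_{K_2}$ is induced by a labelling of the edges of $\mathcal G$.

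This labelling is an immersion of $\mathcal G$ into the rose of $F$. Indeed, distinct $v_i$ are $\La_1$-inequivalent. Suppose that $k\in K_0$ moves $v_i$, or $t_i^{-1}v_i$, within its $\La_2$-orbit. Then the image of $k$ in $A(\La_1)/A(\La_1)^{(m)}$ is conjugate into the subgroup generated by the neighbours of $v_i$. By (3), the retraction that kills these neighbours fixes the image of $K_0$. So $k\in K'$. This proves local injectivity at $o$, and the other vertices follow because $K$ normalizes $\La_2$.

By M.~Hall's theorem, $\Phi$ embeds in a finite cover $\mathcal R$ of the rose. Put $\La_3=q^{-1}(\pi_1\mathcal R)$. By Lemma~\ref{lem:ell}, the $\s_0$-elliptic elements of $\La_2$ lie in $\ker q$. So $\La_3\le\La_2$ is admissible. The groups $\La'=\La_3\cap\La^j$ are therefore accessible, and they decrease to $K_3=K\cap\La_3$.

\begin{proof}[Proof of Proposition~\ref{prop:def}]
Attach a variable $u_e$ to each edge $e$ of $\mathcal R$. This defines a family of characters $\chi_u$ of $\La_3$ that are trivial on $K'$. For each $j$, the manifold $N'=\widetilde N/K'$ is an elevation of $N$ to $M_{\La'}$.

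Flowing $c$ forward forever gives a $z$-adically convergent chain that bounds $c$. So, up to sign and the convention for twisted coefficients, the Laurent expansion of the linking number is
\[\lk(c,c')=\sum_{w\in\La'}z^{\psi(w)}\chi_u(w)\,\lambda(c_0,wc'_0).\]
Each power of $z$ receives only finitely many terms. As $j\to\infty$, the series therefore converges $z$-adically to the same sum taken over $K_3$.

By Lemma~\ref{lem:factor}, the coefficients of this limit are polynomials in $u$. Set $u_e=0$ for $e\notin\Phi$, and $u_e=1$ for $e\in\Phi\setminus\{e_1,\dots,e_{d^2}\}$. The labelling of $\mathcal G$ is an immersion, so the surviving elements $w\notin K'$ are those whose edge path is a concatenation of the $\pi_l$. The term linear in $u_{e_l}$ is thus the form \eqref{eq:amp} of $\pi_l$.

These $d^2$ forms are independent. So the Jacobian determinant of the limit with respect to $u_{e_1},\dots,u_{e_{d^2}}$ is nonzero. The same is then true for all large $j$. This is \eqref{eq:jac}, with $\varphi_l$ the class dual to $e_l$.
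\end{proof}

\section{Non-stability}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
By Lemma~\ref{lem:transfer}, it suffices to find an unstable representation of the group $\La'$ of Proposition~\ref{prop:def}. We keep the letters $\Sigma,H,\eta$ for elevations to $N'$ of the data of Proposition~\ref{prop:N}, and we extend $\eta$ by zero to $M'$. The character $\theta'=\theta e^{i\tau\eta}$ agrees with $\theta$ on $E$ and is trivial on $\Sigma$. We show that $\sigma=\theta'\oplus1$ is unstable.

Let $G_\pm$ be the fundamental groups of the components of $E$ containing $H\times\{\pm1\}$. Map them to $\La'$ using a base point in $H\times\{1\}$ and a vertical arc of $H\times[-1,1]$. Both images contain $\pi_1H$. Choose $h_1,h_2\in\pi_1H$ and $\alpha_1,\alpha_2\in H^1(\La';\R)$ with $\alpha_j(h_k)=\delta_{jk}$.

The flat bundle of $\sigma$ is trivial over $\Sigma$. For $x\in\R^3$, cut it along $\Sigma$, reglue it by the rotation through the angle $x_3$, and tensor it with $e^{i(x_1\alpha_1+x_2\alpha_2)}$. This gives a continuous family of representations $\pi_x:\La'\to U(2)$ with
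\[\pi_0=\sigma,\qquad \pi_x(h_j)=e^{ix_j}.\]
The group $\pi_x(G_+)$ commutes with the first coordinate projection $P$. The group $\pi_x(G_-)$ commutes with the rotated projection $P_x$. Note that $PP_xP=\cos^2(x_3)P$.

Fix a small $\ep>0$, and let $S$ be the sphere with centre $(0,0,2\ep)$ and radius $\ep$. Let $J_1,J_2,J_3$ be the angular momentum matrices of spin $n$, and put
\[X_1=\ep J_1/n,\qquad X_2=\ep J_2/n,\qquad X_3=2\ep+\ep J_3/n.\]
These matrices commute asymptotically and asymptotically satisfy the equation of $S$. So they define a $*$-homomorphism $C(S)\to\prod M_{2n+1}/\bigoplus M_{2n+1}$. Apply it to the family $(\pi_x)_{x\in S}$ and lift to unitaries. We get an asymptotic representation $\rho_n:\La'\to U(4n+2)$. On any given finite set it is asymptotically within $O(\ep)$ of $\sigma\otimes1$.

Suppose that $(\rho_n)$ is perturbable to $(\pi_n)$. Apply Lemma~\ref{lem:split}(b) to $G_+$. Apply it also to $G_-$, after conjugating by unitary lifts of the rotation. For small $\ep$ we get projections $P^\pm_n$ that commute with $\pi_n(G_\pm)$ and that lift $P$ and $P_x$, respectively.

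Both projections commute with $\pi_n(h_1)$ and $\pi_n(h_2)$. On the range of $P_n^+$, define
\[X_j'=-i\log\pi_n(h_j)\quad(j=1,2),\qquad X_3'=\arccos\,(P_n^+P_n^-P_n^+)^{1/2}.\]
Identify this range with $\C^{2n+1}$ by a unitary close to $1$. Then $\|X_j'-X_j\|\to0$ for $j=1,2,3$, and $X'_3$ commutes exactly with $X'_1$ and $X'_2$.

We finish as in \cite{Ch}. The hermitian matrix
\[\begin{pmatrix}X_3-2\ep&X_1-iX_2\\X_1+iX_2&2\ep-X_3\end{pmatrix}\]
has the eigenvalue $\ep$ with multiplicity $2n+2$, and the eigenvalue $-\ep(n+1)/n$ with multiplicity $2n$. For large $n$, the same matrix formed from the $X'_j$ therefore has signature $2$. But that matrix splits over the eigenspaces of $X'_3$ into blocks $\left(\begin{smallmatrix}\mu&W\\W^*&-\mu\end{smallmatrix}\right)$, with $\mu$ scalar and $W$ square. Each block has spectrum symmetric about $0$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
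Theorem~\ref{thm:local} gives a non-perturbable asymptotic representation $(\rho_n)$ of $\G$. We make it uniform by Gromov's method, as presented in \cite{D2}. We may assume that $\rho_n(s^{-1})=\rho_n(s)^*$.

Choose a finite open cover of $M$ with a constant cocycle $s_{ij}\in\G$ defining the universal cover. Choose subordinate smooth functions $f_i$ with $\sum f_i^2=1$ and with $f_1=1$ near the base point. For large $n$, functional calculus turns the matrix $(f_if_j\rho_n(s_{ij}))$ into a smooth projection $p_n$; see \cite[Def.~3.3]{D2}.

Together, the $p_n$ form a smooth function with values in matrices over $\prod M_{k_n}$. Modulo $\bigoplus M_{k_n}$, its Grassmann connection is the flat connection whose holonomy is the class of $(\rho_n)$. Hence the curvature of the Grassmann connection of $p_n$ tends to $0$ uniformly. Moreover, its holonomy $\rho'_n(s)$ along the geodesic loop representing $s$ satisfies $\|\rho_n'(s)-\rho_n(s)\|\to0$.

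Geodesic triangles in $\HH$ have area at most $\pi$. So $\sup_{s,t}\|\rho'_n(st)-\rho'_n(s)\rho'_n(t)\|$ is at most $\pi$ times the norm of the curvature \cite[Prop.~4.1]{D2}. Thus $(\rho_n')$ is uniform and is not perturbable.
\end{proof}

\end{document}
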